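\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newenvironment{abs}{\par\noindent\textbf{Abstract.}\enspace\ignorespaces}{\par}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathbb C}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{Dimension-free approximate diagonalization\\ of matrices and quasidiagonal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abs}
We study the approximation of a matrix, in operator norm, by matrices with
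well conditioned eigenvectors. Let $A$ be a complex $n\times n$ matrix with
$\|A\|\le1$, and let $0<\eps\le1$. We prove that $A$ is within $\eps$ of a
diagonalizable matrix with at most $C_0\eps^{-4}$ distinct eigenvalues and
eigenvector condition number at most $\exp(C_0\eps^{-4})$, where $C_0$ is
absolute. Thus approximate diagonalization in the sense of Davies is
possible with a bound independent of the dimension.
A second approximant has spectral projections of norm at most $7/\eps$ and
eigenvector condition number at most $7\sqrt n/\eps$. The dependence on
$\eps$ in these two bounds is optimal up to a logarithmic factor.

It follows that every quasidiagonal operator is a norm limit of algebraic
quasidiagonal operators, which answers a question of Davidson, Herrero and
Salinas. We also prove that, in every finite von Neumann algebra, the
operators similar to normal operators with finite spectrum are norm dense,
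and every quasinilpotent operator is a norm limit of nilpotent operators.
\end{abs}

\section{Introduction}
\label{sec:introduction}

We work over the complex field, and $\|\cdot\|$ is always the operator norm
or the norm of a vector. Write $M_n$ for the algebra of $n\times n$ matrices,
$\|\cdot\|_{\HS}$ for the unnormalized Hilbert--Schmidt norm on $M_n$, and
$\sigma(X)$ for the spectrum of $X$. For an element $X$ of a von Neumann
algebra $\M$, set
\[
 \kappa(X)=\inf\{\|V\|\|V^{-1}\|:V\in\M\text{ is invertible and }
 V^{-1}XV\text{ is normal}\},
\]
with $\inf\varnothing=\infty$. For a matrix, this is the eigenvector
condition number. It is finite exactly when $X$ is diagonalizable. In that
case $X=\sum_{\lambda\in\sigma(X)}\lambda P_\lambda$, and the norms of the
spectral projections $P_\lambda$ are the eigenvalue condition numbers.
An operator is algebraic of degree at most $m$ if a nonzero polynomial of
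degree at most $m$ annihilates it. An operator on a separable Hilbert space
is block diagonal if it is an orthogonal direct sum of finite matrices.
The norm limits of block diagonal operators are the quasidiagonal operators
of Halmos \cite{Halmos}. The symbol $C_0$ denotes an absolute constant,
which may differ between statements.

Diagonalizable matrices are dense in $M_n$, but a diagonalization is only
useful when $\kappa$ is controlled. Davies \cite{Davies} asked how small
$\kappa(X)$ can be made when $\|A\|\le1$ and $\|X-A\|\le\eps$.
His conjecture, that a bound $c_n/\eps$ is always attainable, was proved by
Banks, Kulkarni, Mukherjee and Srivastava \cite{BKMS}. They obtained
\begin{equation}\label{eq:BKMS}
 \kappa(X)\le4n^{3/2}(1+1/\eps)
\end{equation}
by adding a complex Gaussian matrix to $A$. Real perturbations were treated
in \cite{JSS}. In \cite{BGKS}, Gaussian perturbations were used to separate
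the pseudospectrum along a grid, which led to a fast diagonalization
algorithm. The bounds on $\kappa$ in these works grow polynomially with $n$.
Such growth is inherent in the method, since the eigenvectors of a Gaussian
matrix are themselves ill conditioned for large $n$. Whether any dependence
on $n$ is necessary for the best perturbation was left open.

A closely related problem is older. The norm limits of algebraic operators
on a separable Hilbert space were described by Voiculescu \cite{Voiculescu},
and Apostol and Voiculescu \cite{AV} proved that quasinilpotent operators
are limits of nilpotent ones. These results do not produce approximants
inside a given block diagonal algebra. Davidson, Herrero and Salinas asked
whether every quasidiagonal operator is a norm limit of algebraic
quasidiagonal operators. We refer to Marcoux \cite{Marcoux} for the history
of this question and for partial results; we know of no later solution.
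One cannot simply cut the blocks into pieces of bounded size, by an example
of Szarek \cite{Szarek}. In finite von Neumann algebras, Haagerup and
Schultz \cite{HS} constructed invariant projections associated with Borel
subsets of the plane. The angles between these projections need not be
bounded below, even for the circular operator \cite{DK}.

We address two questions. Can $\kappa(X)$ be bounded in terms of $\eps$
alone? Can $X$ also be chosen algebraic, with degree bounded in terms of
$\eps$ alone? Both answers are affirmative.
Theorem~\ref{thm:matrix-main} shows that every $A\in M_n$ with $\|A\|\le1$
is within $\eps$ of a matrix $X$ such that
\[
 \#\sigma(X)\le C_0\eps^{-4},\qquad \kappa(X)\le\exp(C_0\eps^{-4}).
\]
The eigenvalues lie in a grid that depends only on $\eps$.
Theorem~\ref{thm:finite-main} gives the same conclusion, with $\eps^{-6}$
in place of $\eps^{-4}$, in every finite von Neumann algebra.
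The question of Davidson, Herrero and Salinas is answered in
Corollary~\ref{cor:quasidiagonal}, and approximation by nilpotent operators
is treated in Corollary~\ref{cor:nilpotent}.

Our second main result gives bounds that are linear in $1/\eps$.
Theorem~\ref{thm:sharp} provides a diagonalizable $X\in M_n$ with
$\|X-A\|\le\eps$ and
\[
 \|P_\lambda\|\le\frac7\eps,\qquad
 \|(z-X)^{-1}\|\le\frac{12}{\eps\dist(z,\sigma(X))},\qquad
 \kappa(X)\le\frac{7\sqrt n}{\eps}.
\]
The first two bounds do not involve $n$, and the third improves the order of
\eqref{eq:BKMS} by a factor $n$. We do not determine the optimal growth in
$\eps$ of a dimension-free bound for $\kappa$; see Remark~\ref{rem:open}.

The plan of the proof has a parallel in Wu's work on sampling of operator orbits
\cite{Wu}. There the spectrum of a positive operator is divided into bands,
and a norm estimate is proved on each band with no reference to its
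dimension. The continuous parameter is then rounded to a grid in such a way
that errors from different bands do not accumulate. As a result, the number
of samples depends on the number of occupied bands and not on their
multiplicities \cite[Lemma~2.3, Proposition~2.4 and Theorem~4.5]{Wu}.
We apply a similar scheme to the eigenvalues of a nonnormal operator, with
square cells in place of bands. In \cite{Wu} the estimate on each band rests
on the spectral theorem. Here it is false in general, as a Jordan block
shows, and it has to be created by the perturbation.

To create it, we maximize an average of logarithms of determinants minus a
quadratic penalty, and test the maximum against perturbations of small rank.
Testing a potential on rank one updates in order to control an operator norm
is the principle behind the theorem of Batson, Spielman and Srivastava
\cite{BSS} used in \cite{Wu}. Maximizing the modulus of a polynomial in order
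to stay away from its zeros is a known approach to Ball's complex plank
theorem \cite{Ball,OM,GKP}, and Proposition~\ref{prop:plank} is an operator
version of that argument. Removing a grid from the spectrum appears in
\cite{FR,BGKS}. The use of the area where the resolvent is large to bound
eigenvalue condition numbers is from \cite{BKMS}.

Section~\ref{sec:determinants} makes finitely many operators invertible by
one small perturbation. Section~\ref{sec:cells} rounds the spectrum to a
grid and proves the theorem for finite von Neumann algebras.
Section~\ref{sec:matrices} contains the stronger bounds for matrices and
the lower bounds. Section~\ref{sec:consequences} gives the applications to
quasidiagonal operators, nilpotent approximation and sampling.

\section{Determinants and simultaneous invertibility}
\label{sec:determinants}

We first recall three properties of the Fuglede--Kadison determinant.
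We then show that $N$ operators can be made invertible by a common
perturbation of norm $\eps$, with inverses of norm $O(\sqrt N/\eps)$.
It is essential for Section~\ref{sec:cells} that the exponent of $N$ is
smaller than one.

Let $\M$ be a von Neumann algebra with a faithful normal tracial state
$\tau$. Put $\|x\|_1=\tau(|x|)$, $\|x\|_2=\tau(x^*x)^{1/2}$ and
$L(x)=\tau(\log|x|)\in[-\infty,\infty)$.
For $\M=M_n$, this is $L(x)=n^{-1}\log|\det x|$.
We use the following facts.
\begin{enumerate}[(D1)]
\item $L(xy)=L(x)+L(y)$ for all $x,y\in\M$; see \cite{FK,Brown}.
\item For $x,y\in\M$, the function $\zeta\mapsto L(x+\zeta y)$ is
subharmonic on $\C$ or identically $-\infty$; see \cite{Brown}.
\item Every ball $\{x\in\M:\|x\|\le R\}$ is complete for $\|\cdot\|_1$,
and $L$ is upper semicontinuous on it for this metric.
\end{enumerate}
The completeness in (D3) is standard. For the semicontinuity, write
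$L(x)=\inf_{t>0}\frac12\tau(\log(x^*x+t))$. For fixed $t$, the function under
the infimum is a uniform limit on the ball of functions $\tau(g(x^*x))$ with
$g$ a polynomial, and these are Lipschitz for $\|\cdot\|_1$.

We also use Ekeland's principle \cite{Ekeland}. Let $F$ be an upper
semicontinuous function on a complete metric space $(\mathcal B,d)$ that is
bounded above and not identically $-\infty$. Then, for every $\delta>0$,
there is $E\in\mathcal B$ such that $F(E)>-\infty$ and
$F(E')\le F(E)+\delta\,d(E',E)$ for all $E'\in\mathcal B$.

\begin{prop}\label{prop:plank}
Let $\M$ be a finite von Neumann algebra, let $Y_1,\ldots,Y_N\in\M$, and let
$\eps>0$. There is $E\in\M$ with $\|E\|\le\eps$ such that every $Y_j+E$ is
invertible and
\[
 \|(Y_j+E)^{-1}\|\le\frac{6\sqrt N}{\eps},\qquad 1\le j\le N.
\]
\end{prop}

\begin{proof}
A finite von Neumann algebra is a direct product of algebras with faithful
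normal tracial states. Since the bounds are uniform, we may assume that $\M$
has such a state $\tau$. By scaling, we may also take $\eps=1$. Set
\[
 R=2+\max_j\|Y_j\|,\qquad r=\frac1{2\sqrt N},\qquad
 \delta=\min\Bigl\{r,\frac1{3R}\Bigr\}.
\]
On $\mathcal B=\{E\in\M:\|E\|\le R\}$, define
\[
 F(E)=\frac1N\sum_{j=1}^NL(Y_j+E)-2\|E\|_2^2.
\]
This function is bounded above, upper semicontinuous by (D3), and finite at
$E=R\cdot1$. Ekeland's principle gives $E\in\mathcal B$ such that all the
numbers $L(Y_j+E)$ are finite and
\begin{equation}\label{eq:ekeland}
 F(E')\le F(E)+\delta\|E'-E\|_1,\qquad E'\in\mathcal B.
\end{equation}

We first prove that $\|E\|\le1$. Let $p$ be the spectral projection of $|E|$
for $(1,\infty)$. By (D2), the function
\[
 \Psi(t)=\frac1N\sum_{j=1}^NL\bigl(Y_j(1-p+tp)+E\bigr)
\]
is subharmonic. Hence there is $t\in\C$ with $|t|=2$ and
$\Psi(t)\ge\Psi(1)$. Put $E'=E(1-p+t^{-1}p)\in\mathcal B$. Then
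$(Y_j+E')(1-p+tp)=Y_j(1-p+tp)+E$, so (D1) gives
\[
 \frac1N\sum_{j=1}^NL(Y_j+E')=\Psi(t)-\tau(p)\log2
 \ge\frac1N\sum_{j=1}^NL(Y_j+E)-\tau(p)\log2.
\]
Moreover,
\[
 \|E\|_2^2-\|E'\|_2^2=\tfrac34\tau(|E|^2p)\ge\tfrac34\tau(p),\qquad
 \|E'-E\|_1\le\tfrac32R\,\tau(p).
\]
Thus \eqref{eq:ekeland} yields $(\frac32-\log2)\tau(p)\le\frac12\tau(p)$.
Since $\log2<1$, we obtain $p=0$.

Now fix $j$ and put $Y=Y_j+E$. Since $\M$ is finite, $Y=U|Y|$ with $U\in\M$
unitary. Let $p$ now be the spectral projection of $|Y|$ for $[0,r/e]$.
For $|\zeta|=r$, the operator $E_\zeta=E+\zeta Up$ belongs to $\mathcal B$,
and $\|E_\zeta-E\|_1=r\tau(p)$. We average \eqref{eq:ekeland} with
$E'=E_\zeta$ over the circle $|\zeta|=r$.

The mean of $\|E_\zeta\|_2^2$ is $\|E\|_2^2+r^2\tau(p)$.
For $i\ne j$, the mean of $L(Y_i+E_\zeta)$ is at least $L(Y_i+E)$, by (D2).
For $i=j$, we have $Y_j+E_\zeta=U(|Y|+\zeta p)$, and $p$ commutes with $|Y|$.
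The mean of $\log|s+\zeta|$ equals $\log r$ for $0\le s\le r$.
Hence the mean of $L(Y_j+E_\zeta)$ equals
\[
 \tau\bigl((1-p)\log|Y|\bigr)+\tau(p)\log r\ge L(Y)+\tau(p).
\]
Combining these estimates gives
\[
 \frac{\tau(p)}N\le(2r^2+\delta r)\tau(p)\le\frac{3\tau(p)}{4N}.
\]
Thus $p=0$. It follows that $Y$ is invertible and
$\|Y^{-1}\|\le e/r\le6\sqrt N$.
\end{proof}

The order $\sqrt N/\eps$ is optimal already for $\M=\C$: choose the numbers
$Y_j$ to form a $C_0\eps/\sqrt N$-net of the disk $|z|\le\eps$.

\section{Spectral cells and rounding}
\label{sec:cells}

We now divide the plane into cells and replace the part of the operator that
belongs to each cell by a scalar. The replacement is made on mutually
orthogonal subspaces, so the total error is the largest error of a single
cell. Proposition~\ref{prop:plank} supplies the estimate on each cell.

Fix an integer $q\ge1$, and put $h=4/q$ and $m=q^2$. Divide the square
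$[-2,2]^2\subset\C$ into closed squares $Q_1,\ldots,Q_m$ of side $h$, with
centers $a_1,\ldots,a_m$. We call $X\in\M$ \emph{$q$-triangular} if there
are mutually orthogonal projections $p_1,\ldots,p_m\in\M$, possibly zero,
with sum $1$ such that
\begin{equation}\label{eq:triangular}
 p_iXp_j=0\quad\text{for }i>j,\qquad p_jXp_j=a_jp_j\quad\text{for all }j.
\end{equation}

\subsection{Rounding to a triangular operator}

\begin{lem}\label{lem:rounding}
Let $X\in\M$, and let $e_1,\ldots,e_m\in\M$ be idempotents that commute with
$X$, have sum $1$, and satisfy $e_ie_j=0$ for $i\ne j$. Suppose that
$T_1,\ldots,T_m\in\M$ commute with all the $e_i$ and satisfy
\[
 T_je_j=(X-a_j)e_j,\qquad\|T_j\|\le\eta,\qquad1\le j\le m.
\]
Then there is a $q$-triangular $X'\in\M$ with $\|X'-X\|\le\eta$.
\end{lem}

\begin{proof}
Let $s_j\in\M$ be the orthogonal projection onto the closed subspace
$\ran(e_1+\cdots+e_j)$, and put $s_0=0$ and $p_j=s_j-s_{j-1}$.
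Each subspace $\ran s_j$ is invariant under $X$ and under every $T_i$.
In particular, $p_iXp_j=0$ for $i>j$.

For $\xi\in\ran p_j$, we have $\xi-e_j\xi\in\ran s_{j-1}$. Since
$X-a_j-T_j$ annihilates $e_j\xi$ and preserves $\ran s_{j-1}$, it follows
that $p_j(X-a_j-T_j)\xi=0$. Hence $p_j(X-a_j)p_j=p_jT_jp_j$, and
\[
 X'=X-\sum_{j=1}^mp_jT_jp_j
\]
satisfies \eqref{eq:triangular}. The last sum is an orthogonal direct sum,
so its norm is at most $\eta$.
\end{proof}

\begin{lem}\label{lem:similarity}
Let $X\in\M$ be $q$-triangular, with $\|X\|\le2$. Then
$\prod_{j=1}^m(X-a_j)=0$ and $\kappa(X)\le14^m$. Moreover,
$a_j\in\sigma(X)$ whenever $p_j\ne0$.
\end{lem}

\begin{proof}
By \eqref{eq:triangular}, the operator $X-a_j$ maps $\ran(p_1+\cdots+p_j)$
into $\ran(p_1+\cdots+p_{j-1})$. This gives the polynomial identity.
Lagrange interpolation then shows that the operators
\[
 f_j=\prod_{i\ne j}\frac{X-a_i}{a_j-a_i}
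\]
are idempotents with sum $1$, that $f_if_j=0$ for $i\ne j$, and that
$Xf_j=a_jf_j$. Since $p_jf_jp_j=p_j$, the last assertion follows.

For $t\ge h$, at most $9t^2/h^2$ centers lie within distance $t$ of $a_j$.
Hence the $\ell$th nearest of the other centers is at distance at least
$h\sqrt\ell/3$. Using $(m-1)!\ge(m/e)^{m-1}$ and $h\sqrt m=4$, we obtain
\[
 \prod_{i\ne j}|a_j-a_i|\ge\Bigl(\frac{4}{3\sqrt e}\Bigr)^{m-1}
 \ge\Bigl(\frac45\Bigr)^{m-1}.
\]
Since $\|X-a_i\|\le5$, it follows that $\|f_j\|\le7^{m-1}$.

Set $H=\sum_jf_j^*f_j$. Then $\|H\|\le m\,49^{m-1}$, and Cauchy--Schwarz
applied to $\xi=\sum_jf_j\xi$ gives $H\ge m^{-1}$. The identity
$Hf_j=f_j^*f_j=f_j^*H$ shows that each $H^{1/2}f_jH^{-1/2}$ is an orthogonal
projection. Thus $H^{1/2}XH^{-1/2}=\sum_ja_jH^{1/2}f_jH^{-1/2}$ is normal,
and $\kappa(X)\le m\,7^{m-1}\le14^m$.
\end{proof}

\subsection{Approximation in finite von Neumann algebras}

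The next lemma removes the grid $\Gamma=\bigcup_j\partial Q_j$ from the
spectrum. If the grid is sampled at $N$ equally spaced points, the spacing
has order $1/N$, whereas Proposition~\ref{prop:plank} clears a disk of
radius of order $1/\sqrt N$ about each point. For large $N$, these disks
cover the grid.

\begin{lem}\label{lem:grid}
Let $\M$ be a finite von Neumann algebra, let $A\in\M$, and let $0<\eps\le1$.
There is $X\in\M$ such that $\|X-A\|\le\eps/2$,
$\sigma(X)\cap\Gamma=\varnothing$, and
\[
 \|(z-X)^{-1}\|\le5000\,q\,\eps^{-2},\qquad z\in\Gamma.
\]
\end{lem}

\begin{proof}
Put $k=\lceil(96/\eps)^2\rceil$, so that $96/\eps\le\sqrt k\le97/\eps$.
Divide every side of every $Q_j$ into $k$ equal segments, and let $Z$ be the
set of their endpoints. Then $\#Z\le4kq^2$. Apply
Proposition~\ref{prop:plank}, with $\eps/2$ in place of $\eps$, to the
operators $A-z$, $z\in Z$. We obtain $X=A+E$ with
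\[
 \|(z-X)^{-1}\|\le B:=24q\sqrt k/\eps,\qquad z\in Z.
\]
Every point of $\Gamma$ is within $2/(qk)$ of $Z$, and
$2B/(qk)=48/(\eps\sqrt k)\le1/2$. By the Neumann series, the resolvent
exists on $\Gamma$ and has norm at most $2B\le48\cdot97\,q\eps^{-2}$ there.
\end{proof}

\begin{thm}\label{thm:finite-main}
Let $\M$ be a finite von Neumann algebra, let $A\in\M$ satisfy $\|A\|\le1$,
and let $0<\eps\le1$. Set $q=\lceil2\cdot10^5\eps^{-3}\rceil$.
There is a $q$-triangular $X\in\M$ with $\|X-A\|\le\eps$.
In particular, $X$ is algebraic of degree at most $C_0\eps^{-6}$, and
$\kappa(X)\le\exp(C_0\eps^{-6})$.
\end{thm}

\begin{proof}
Let $X_0$ be the operator given by Lemma~\ref{lem:grid}. Since
$\|X_0\|\le3/2$, its spectrum lies in the union of the interiors of the
squares $Q_j$. Define
\[
 e_j=\frac1{2\pi i}\int_{\partial Q_j}(z-X_0)^{-1}\,dz,\qquad
 T_j=\frac1{2\pi i}\int_{\partial Q_j}(z-a_j)(z-X_0)^{-1}\,dz.
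\]
By the holomorphic functional calculus, the $e_j$ are idempotents as in
Lemma~\ref{lem:rounding}, and $T_j=(X_0-a_j)e_j$. The contour has length
$4h$, and $|z-a_j|\le h$ on it. Therefore
\[
 \|T_j\|\le h^2\cdot5000\,q\,\eps^{-2}=\frac{80000}{q\eps^2}\le\frac\eps2.
\]
Lemma~\ref{lem:rounding} gives a $q$-triangular $X$ with
$\|X-X_0\|\le\eps/2$. Since $\|X\|\le2$, the remaining assertions follow
from Lemma~\ref{lem:similarity}.
\end{proof}

\begin{remark}
The finiteness assumption cannot be omitted. If $\M$ is not finite, it
contains a nonunitary isometry, which is at distance at least one from every
invertible element. On the other hand, every operator with finite spectrum
is a limit of invertible elements. Thus a von Neumann algebra is finite if
and only if its algebraic elements are norm dense.
\end{remark}

\section{Condition numbers of matrices}
\label{sec:matrices}

For matrices, the finite set of points in Lemma~\ref{lem:grid} can be
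replaced by area measure. The average of the logarithms of the determinants
then becomes the sum of the squared moduli of the eigenvalues. We show that
the resulting extremal matrix has a resolvent of weak type $L^2$, and deduce
all the estimates from this fact.

Area measure on $\C$ is denoted by $d^2z$, and $|\Omega|$ is the area of
$\Omega$. For $u,v\in\C^n$, the matrix $uv^*$ acts by
$\xi\mapsto\langle\xi,v\rangle u$.

\subsection{An extremal perturbation}

For $X\in M_n$, let $G(X)=\sum_{i=1}^n|\lambda_i(X)|^2$, where the
eigenvalues are listed with algebraic multiplicity. The function $G$ is
continuous, and Schur's triangular form gives $G(X)\le\|X\|_{\HS}^2$.
Fix $A\in M_n$ with $\|A\|\le1$, fix $0<\eps\le1$, and put $K=49/\eps^2$.
Since $K>1$, the function
\begin{equation}\label{eq:functional}
 X\longmapsto G(X)-K\|X-A\|_{\HS}^2
\end{equation}
tends to $-\infty$ at infinity and attains its maximum.
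Throughout this subsection, $X$ is a maximizer and $E=X-A$.

\begin{lem}\label{lem:weak-type}
Let $u,v$ be unit vectors, and set $f(z)=\langle(z-X)^{-1}u,v\rangle$.
Then the following hold.
\begin{enumerate}[(i)]
\item For every $r>0$,
$\displaystyle\frac2\pi\int_{\C}\log^+(r|f|)\,d^2z\le Kr^2$.
\item For every $t>0$, $|\{|f|>t\}|\le\pi eK/t^2$.
\item For every disk $\Omega$ of radius $R$,
$\displaystyle\int_\Omega|f|\,d^2z\le2\pi R\sqrt{eK}$.
\end{enumerate}
Moreover, $\|E\|\le\eps$.
\end{lem}

\begin{proof}
For $|\lambda|<R$, we have
$\frac2\pi\int_{|z|<R}\log|z-\lambda|\,d^2z=|\lambda|^2+c_R$, where $c_R$
depends only on $R$. Also,
\[
 \det(z-X-\zeta uv^*)=(1-\zeta f(z))\det(z-X).
\]
Let $\zeta=re^{i\theta}$ and $R>\|X\|+r$. These two identities give
\[
 g(\theta):=G(X+\zeta uv^*)-G(X)
 =\frac2\pi\int_{|z|<R}\log|1-\zeta f(z)|\,d^2z.
\]
The integrand is a difference of two sums of functions $\log|z-\lambda|$
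with $|\lambda|<R$, so Fubini's theorem applies to averages in $\theta$.
Since $X$ maximizes \eqref{eq:functional},
\begin{equation}\label{eq:maximality}
 g(\theta)\le K\bigl(r^2+2\operatorname{Re}(\overline\zeta\langle Ev,u\rangle)\bigr).
\end{equation}
By Jensen's formula, the mean of $\log|1-re^{i\theta}w|$ over $\theta$ is
$\log^+(r|w|)$. Averaging \eqref{eq:maximality} and letting $R\to\infty$
proves (i). Taking $r=\sqrt e/t$ in (i) proves (ii). Part (iii) follows from
\[
 \int_\Omega|f|\,d^2z
 \le\int_0^\infty\min\{\pi R^2,\pi eKt^{-2}\}\,dt=2\pi R\sqrt{eK}.
\]

To estimate $s=\|E\|$, choose the unit vectors so that $Ev=su$. Then
\eqref{eq:maximality} reads $g(\theta)\le K(r^2+2sr\cos\theta)$.
Multiply by $1-\cos\theta\ge0$ and average. The mean of $g$ is nonnegative,
so
\[
 K(sr-r^2)\le\frac1{2\pi}\int_0^{2\pi}g(\theta)\cos\theta\,d\theta.
\]
The mean of $\cos\theta\,\log|1-re^{i\theta}w|$ equals
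$-\frac12\operatorname{Re}(rw)$ if $r|w|\le1$, and equals
$-\frac12\operatorname{Re}(1/(rw))$ if $r|w|>1$. In both cases its modulus is
at most $r|w|/2$. Hence (iii) gives
\[
 K(sr-r^2)\le\frac r\pi\int_{|z|<R}|f|\,d^2z\le2rR\sqrt{eK}.
\]
Divide by $Kr$, let $r\downarrow0$, and then let $R\downarrow\|X\|$. Since
$\|X\|\le1+s$, we obtain
\[
 s\le2\sqrt{e/K}\,(1+s)\le\frac\eps2(1+s).
\]
As $\eps\le1$, this implies $s\le\eps$.
\end{proof}

\begin{thm}\label{thm:sharp}
Let $A\in M_n$ satisfy $\|A\|\le1$, and let $0<\eps\le1$. Every maximizer
$X$ of \eqref{eq:functional} is diagonalizable and satisfies
$\|X-A\|\le\eps$. Its spectral projections $P_\lambda$ and its resolvent have
the following properties.
\begin{enumerate}[(i)]
\item For all unit vectors $u,v$,
$\sum_{\lambda\in\sigma(X)}|\langle P_\lambda u,v\rangle|^2\le49/\eps^2$.
In particular, $\|P_\lambda\|\le7/\eps$.
\item For $z\notin\sigma(X)$,
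$\|(z-X)^{-1}\|\le12/(\eps\dist(z,\sigma(X)))$.
\item $\kappa(X)\le7\sqrt n/\eps$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that the resolvent has a pole of order $k\ge2$. Then so does $f$, for
suitable $u,v$, and $|\{|f|>t\}|\ge ct^{-2/k}$ for some $c>0$ and all large
$t$. This contradicts Lemma~\ref{lem:weak-type}(ii). Hence $X$ is
diagonalizable, and $f(z)=\sum_\lambda c_\lambda/(z-\lambda)$ with
$c_\lambda=\langle P_\lambda u,v\rangle$.

\emph{(i)} Fix $0<\gamma<1$. For small $r$, the disks
$|z-\lambda|<r\gamma|c_\lambda|$ are disjoint, and on each of them
$|f(z)|\ge\gamma|c_\lambda|/|z-\lambda|$. Since
$\frac2\pi\int_{|z|<b}\log(b/|z|)\,d^2z=b^2$,
Lemma~\ref{lem:weak-type}(i) gives
$r^2\gamma^2\sum_\lambda|c_\lambda|^2\le Kr^2$. Let $\gamma\uparrow1$.

\emph{(ii)} Put $d=\dist(z,\sigma(X))$. The function $\log^+(r|f|)$ is
subharmonic in the open disk of radius $d$ about $z$. Thus
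Lemma~\ref{lem:weak-type}(i) gives $2d^2\log^+(r|f(z)|)\le Kr^2$.
Taking $r=d/\sqrt K$ yields $|f(z)|\le\sqrt{eK}/d\le12/(\eps d)$.

\emph{(iii)} Let $k_\lambda$ be the rank of $P_\lambda$, and write
$P_\lambda=V_\lambda W_\lambda^*$ with $V_\lambda,W_\lambda$ of size
$n\times k_\lambda$. Then $W_\lambda^*V_\mu$ is the identity for
$\lambda=\mu$ and is zero otherwise. Let $D=(D_\lambda)$ be a family of
positive definite $k_\lambda\times k_\lambda$ matrices. The matrix $V_D$
with block columns $V_\lambda D_\lambda^{1/2}$ diagonalizes $X$, and its
inverse has block rows $D_\lambda^{-1/2}W_\lambda^*$. Therefore
\[
 2\kappa(X)\le\|V_D\|^2+\|V_D^{-1}\|^2
 =\max_{\rho,\rho'}\sum_\lambda
 \bigl(\tr(\alpha_\lambda D_\lambda)+\tr(\beta_\lambda D_\lambda^{-1})\bigr),
\]
where $\rho,\rho'$ range over the positive semidefinite matrices of trace
one, $\alpha_\lambda=V_\lambda^*\rho V_\lambda$, and
$\beta_\lambda=W_\lambda^*\rho'W_\lambda$. The sum is continuous, convex in
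$D$, and affine in the pair $(\rho,\rho')$, which ranges over a compact
convex set. By the minimax theorem \cite{Sion}, the infimum over $D$ and the
maximum may be interchanged.

For positive definite $k\times k$ matrices $\alpha,\beta$, put
$T=(\alpha^{1/2}\beta\alpha^{1/2})^{1/2}$. The choice
$D=\alpha^{-1/2}T\alpha^{-1/2}$ gives
\[
 \inf_{D>0}\bigl(\tr(\alpha D)+\tr(\beta D^{-1})\bigr)
 \le2\tr T\le2\sqrt{k\tr(\alpha\beta)}.
\]
Adding a small multiple of the identity to $\alpha$ and $\beta$ extends the
resulting bound to semidefinite matrices. Now
$\tr(\alpha_\lambda\beta_\lambda)=\tr(\rho P_\lambda\rho'P_\lambda^*)$.
By (i), the sum of these numbers is at most $K$ when $\rho$ and $\rho'$ have
rank one. By convexity, the same holds for all $\rho,\rho'$. Since
$\sum_\lambda k_\lambda=n$, Cauchy--Schwarz gives $\kappa(X)\le\sqrt{nK}$.
\end{proof}

\subsection{Bounds independent of the dimension}

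The extremal matrix need not have gaps in its spectrum. We therefore obtain
the estimate on each cell from an area integral instead of a contour
integral.

\begin{thm}\label{thm:matrix-main}
Let $A\in M_n$ satisfy $\|A\|\le1$, and let $0<\eps\le1$.
Set $q=\lceil750\,\eps^{-2}\rceil$. There is a $q$-triangular $X\in M_n$
with $\|X-A\|\le\eps$. In particular,
\[
 \#\sigma(X)\le C_0\eps^{-4},\qquad\kappa(X)\le\exp(C_0\eps^{-4}).
\]
\end{thm}

\begin{proof}
Let $X_0=\sum_\lambda\lambda P_\lambda$ be a maximizer of
\eqref{eq:functional} with $\eps/2$ in place of $\eps$. Thus
$\sqrt K=14/\eps$ and $\|X_0-A\|\le\eps/2$. Assign each eigenvalue to one
square $Q_j$ that contains it, and let $e_j$ be the sum of the corresponding
projections $P_\lambda$.

Put $\chi(t)=\min\{1,\max\{2-t,0\}\}$, and define
\[
 \varphi_j(z)=(z-a_j)\chi(|z-a_j|/h),\qquad
 T_j=\sum_\lambda\varphi_j(\lambda)P_\lambda.
\]
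Since $\varphi_j(z)=z-a_j$ on $Q_j$, we have $T_je_j=(X_0-a_j)e_j$.
Clearly, $T_j$ commutes with every $e_i$. The function $\varphi_j$ is
Lipschitz, it is supported in the disk $\Omega_j$ of radius $2h$ about
$a_j$, and $|\overline\partial\varphi_j|\le1$ almost everywhere.
The Cauchy--Pompeiu formula
$\varphi_j(\lambda)=-\frac1\pi\int\overline\partial\varphi_j(z)(z-\lambda)^{-1}d^2z$
and Lemma~\ref{lem:weak-type}(iii) give, for unit vectors $u,v$,
\[
 |\langle T_ju,v\rangle|
 \le\frac1\pi\int_{\Omega_j}|\langle(z-X_0)^{-1}u,v\rangle|\,d^2z
 \le4h\sqrt{eK}=\frac{224\sqrt e}{q\eps}\le\frac\eps2.
\]
Lemmas~\ref{lem:rounding} and~\ref{lem:similarity} complete the proof.
\end{proof}

\begin{example}\label{ex:lower}
The first lower bound uses the Jordan block, as in \cite{Davies,BKMS}.
Let $J\in M_k$ be the nilpotent Jordan block, with $k\ge2$ and
$k\eps\le1/4$. Suppose that $X$ is diagonalizable and $\|X-J\|\le\eps$.
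For $\ell\le k$, we have $\|X^\ell-J^\ell\|\le(1+\eps)^\ell-1\le2\ell\eps$.
Hence $\|X^{k-1}\|\ge1/2$, and $|\lambda|^k\le2k\eps$ for every
$\lambda\in\sigma(X)$. It follows that
\[
 \tfrac12\le k(2k\eps)^{1-1/k}\max_\lambda\|P_\lambda\|.
\]
For small $\eps$, the choice $k=\lceil\log(1/\eps)\rceil$ gives
$\max_\lambda\|P_\lambda\|\ge1/(4ek^2\eps)$. Both $\kappa(X)$ and
$\sup_z\dist(z,\sigma(X))\|(z-X)^{-1}\|$ are at least
$\max_\lambda\|P_\lambda\|$. Thus the factor $1/\eps$ in
Theorem~\ref{thm:sharp} is optimal up to a power of $\log(1/\eps)$.

Next, let $A$ be normal, and let $\sigma(A)$ be a maximal $3\eps$-separated
subset of the closed unit disk. If $\|X-A\|\le\eps$, the spectrum of
$A+t(X-A)$, $0\le t\le1$, stays in the disjoint closed disks of radius
$\eps$ about the eigenvalues of $A$. By continuity, each of these disks
contains an eigenvalue of $X$. Hence $\#\sigma(X)\ge1/(9\eps^2)$.
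\end{example}

\begin{remark}\label{rem:open}
The best dimension-free bound for $\kappa(X)$ lies between a constant
multiple of $\eps^{-1}\log^{-2}(1/\eps)$ and $\exp(C_0\eps^{-4})$.
We do not know whether it is polynomial in $1/\eps$. The optimal order of
the degree lies between $\eps^{-2}$ and $\eps^{-4}$. Our proofs show that
the perturbations exist, but they do not give an efficient algorithm for
finding them.
\end{remark}

\section{Quasidiagonal operators, nilpotents and sampling}
\label{sec:consequences}

The grid in Theorem~\ref{thm:matrix-main} is the same in every dimension.
The theorem can therefore be applied to infinitely many blocks at once.

\begin{cor}\label{cor:quasidiagonal}
Let $T$ be quasidiagonal with $\|T\|\le1$, and let $0<\eps\le1$. There is a
block diagonal operator $X$ with $\|T-X\|\le\eps$ that is algebraic of degree
at most $C_0\eps^{-4}$ and is similar to a normal operator. In particular,
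the quasidiagonal operators are exactly the norm limits of algebraic
quasidiagonal operators.
\end{cor}

\begin{proof}
Choose a block diagonal operator $T'=\bigoplus_kT_k$, $T_k\in M_{n_k}$, with
$\|T-T'\|\le\eps/2$. Then $\|T_k\|\le3/2$. Apply
Theorem~\ref{thm:matrix-main} to each $\frac23T_k$, with $\eps/3$ in place of
$\eps$. The resulting matrices $X_k$ are $q$-triangular for the same $q$.
Their direct sum is therefore a $q$-triangular element of
$\prod_kM_{n_k}$ of norm at most $2$. By Lemma~\ref{lem:similarity},
$X=\frac32\bigoplus_kX_k$ has the required properties. The last assertion
follows by scaling, since the set of quasidiagonal operators is norm closed.
\end{proof}

Write $r(T)$ for the spectral radius of $T$.

\begin{cor}\label{cor:nilpotent}
The following hold.
\begin{enumerate}[(i)]
\item If $T$ belongs to a finite von Neumann algebra $\M$, its distance from
the nilpotent elements of $\M$ is at most $r(T)$.
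\item If $T$ is quasidiagonal, its distance from the block diagonal nilpotent
operators is at most $r(T)$.
\end{enumerate}
In both cases, a quasinilpotent $T$ is a norm limit of nilpotent operators
of the stated class.
\end{cor}

\begin{proof}
We may assume that $\|T\|\le1$. Fix $b>r(T)$. By upper semicontinuity of the
spectrum, $r(X)<b$ whenever $\|X-T\|\le\eps$ and $\eps$ is sufficiently
small. Take $X$ from Theorem~\ref{thm:finite-main} in case (i), and from the
proof of Corollary~\ref{cor:quasidiagonal} in case (ii). In either case, $X$
is upper triangular with respect to finitely many projections $p_j$ in the
relevant algebra, with scalar diagonal blocks $b_jp_j$. By
Lemma~\ref{lem:similarity}, $b_j\in\sigma(X)$ whenever $p_j\ne0$. The
operator $X-\sum_jb_jp_j$ is strictly upper triangular, hence nilpotent, and
its distance from $T$ is at most $\eps+b$. Let $\eps\downarrow0$ and then
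$b\downarrow r(T)$.
\end{proof}

We end with a consequence for the sampling problem of \cite{Wu}.
By \cite[Proposition~4.3]{Wu}, the frame operator of an observable system
on $\C^n$ can be reproduced exactly with $n^2$ weighted sampling times.
After a small perturbation of the evolution, the same argument gives a number
of times that does not depend on $n$.

\begin{cor}
Let $0<\eps<1$, and let $A\in M_n$ satisfy $\|A\|<1-\eps$. There are
$X\in M_n$ with $\|X-A\|\le\eps$, a set $\mathcal T$ of at most
$C_0\eps^{-8}$ nonnegative integers, and weights $w_t>0$ such that
\[
 \sum_{t\in\mathcal T}w_t(X^t)^*C^*CX^t=\sum_{t=0}^\infty(X^t)^*C^*CX^t
\]
for every linear map $C$ from $\C^n$ to a Hilbert space.
\end{cor}

\begin{proof}
Take $X$ from Theorem~\ref{thm:matrix-main}, and write
$X=\sum_{j=1}^\ell b_jP_j$, where $b_1,\ldots,b_\ell$ are its distinct
eigenvalues. Then $\ell\le C_0\eps^{-4}$ and $|b_j|<1$. The matrices
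$B_t=(\overline{b_i}^{\,t}b_j^t)_{i,j=1}^\ell$, $t\ge0$, are positive
semidefinite and summable in norm, and they lie in a real vector space of
dimension $\ell^2$. As in the proof of \cite[Proposition~4.3]{Wu},
Tchakaloff's theorem \cite[Corollary~1]{BT} expresses $\sum_tB_t$ as a
positive combination of at most $\ell^2$ of them. The identity
$(X^t)^*C^*CX^t=\sum_{i,j}(B_t)_{ij}P_i^*C^*CP_j$ completes the proof.
\end{proof}

\end{document}
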